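\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Mb}{\overline{M}}
\DeclareMathOperator{\spec}{spec}

\title{The zero-in-the-spectrum question for Euclidean space and tame three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge3$ we construct a complete Riemannian metric on $\RR^n$ whose Hodge Laplacian is invertible on square-integrable forms of every degree. This gives a negative answer to Lott's zero-in-the-spectrum question for topologically tame manifolds, in the optimal range of dimensions. The main step determines all oriented tame three-manifolds that carry such a metric. Its proof splits the de Rham complex of an end into a harmonic part, with its Gauss--Manin connection, and a contractible part, which is controlled by a rapid braiding of the cross-section. As an application, every link complement in $S^3$ carries such a metric. The metrics can be chosen to have discrete spectrum.
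\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a complete connected oriented Riemannian manifold, and let $\Delta=dd^*+d^*d$ act on square-integrable forms of all degrees. We write $\spec(M,g)$ for its spectrum. The condition $0\notin\spec(M,g)$ says that the unreduced $L^2$-cohomology of $M$ vanishes. Lott \cite{Lo1} asked whether zero always lies in the spectrum, and proved that it does in dimensions one and two \cite[\S4]{Lo1}. He considered the question in two further classes. The first consists of the universal covers of closed manifolds, where Farber and Weinberger \cite{FW} found counterexamples in dimensions at least six. The second consists of the \emph{topologically tame} manifolds, that is, the interiors of compact manifolds with boundary \cite[\S6]{Lo1}. To our knowledge the question has remained open in the second class, even for $\RR^n$. Our main result settles it.

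\begin{thmA}
For every $n\ge3$ there is a smooth complete Riemannian metric $g$ on $\RR^n$ with $0\notin\spec(\RR^n,g)$.
\end{thmA}

By Lott's result the bound on $n$ is sharp. Taking products reduces Theorem~A to $n=3$, and in that dimension we obtain a classification. All cohomology has real coefficients.

\begin{thmB}
Let $M$ be the interior of a compact connected oriented three-manifold $\Mb$ with non-empty boundary. Then $M$ has a smooth complete metric $g$ with $0\notin\spec(M,g)$ if and only if the restriction map $H^1(\Mb)\to H^1(\partial\Mb)$ is injective.
\end{thmB}

\subsection*{Strategy of the proof of Theorem~B}
On an end $[0,\infty)\times\Sigma$ write $d=\partial+dt\wedge\partial_t$, where $\partial$ is the exterior derivative of the surface $\Sigma$. This is a flat superconnection over a half-line, with degree-zero part $\partial$. We follow the idea of Mickler's proof of the Cheeger--M\"uller theorem for flat superconnections \cite[\S3]{Mi}. Hodge theory in the fibres splits the complex, after a gauge transformation, into a harmonic part and a contractible part. The harmonic part is the Gauss--Manin connection on $H^*(\Sigma)$, and one shows separately that the contractible part contributes nothing.

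The harmonic part dictates the shape of the metric. We arrange that the norm on $H^1(\Sigma)$ has an exponential dichotomy as $t\to\infty$, in general position with respect to $H^1(\Mb)$. To treat $H^0(\Sigma)$ and $H^2(\Sigma)$, we make the area of $\Sigma$ grow exponentially on one end and decay on the others.

The difficulty lies in the contractible part on the growing end. The product of the area of $\Sigma$ and its first positive eigenvalue is bounded in terms of the genus \cite{He,YY}. Hence the Green operators of the cross-sections are unbounded as $t\to\infty$, however the metrics are chosen.

We obtain a bound on average in $t$. Almost all of the area is placed in many conformally tiny discs, which sweep out \emph{strands} in the end. The flux of a closed two-form through a strand can change only slowly. Meanwhile the strands run very quickly through all permutations of their positions, and through all choices of over- and under-crossings. The average over permutations removes the interaction between different strands, and the average over crossings makes their linking small. A slowly varying flux therefore has a primitive of controlled norm (Proposition~\ref{prop:vortex}). This is enough to carry out the splitting with uniform constants (Proposition~\ref{prop:split}).

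A rescaling by form degree then improves the conclusion of both theorems.

\begin{thmC}
Let $(M,g)$ be complete and non-compact, with $0\notin\spec(M,g)$. Then $g$ is conformal to a complete metric whose Hodge Laplacian is invertible and has compact resolvent.
\end{thmC}

\subsection*{Relation to earlier work}
The examples of \cite{FW}, and their generalization by Higson, Roe and Schick \cite{HRS}, are obtained by attaching cells equivariantly. They are not contractible. Gromov's conjecture that zero lies in the spectrum of a \emph{uniformly} contractible manifold \cite{Gr} is a different statement, which Yu \cite{Yu} proved in finite asymptotic dimension. Our metrics do not bear on it (Remark~\ref{rem:limits}).

The use of the bundle $H^1(\Sigma)$ over a half-line, with its $L^2$ metric, to compute the $L^2$-cohomology of an end is due to Lott \cite{Lo2}, who applied it to hyperbolic three-manifolds. The splitting in \cite{Mi} concerns superconnections of finite rank. We take the method from there and prove the version we need directly. Our estimate for one-forms is a bound on helicity, whose relation to linking is classical \cite{AK}. The braiding was suggested by the Litz wire of electrical engineering, in which insulated strands are transposed to suppress eddy currents.

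\section{Preliminaries}\label{sec:prelim}

\subsection{A criterion}
On a complete manifold, $d+d^*$ and its square are essentially self-adjoint on smooth compactly supported forms \cite{Ch}. So $0\notin\spec(M,g)$ if and only if $\|\alpha\|\le C\|(d+d^*)\alpha\|$ for all such forms.

\begin{lemma}\label{lem:criterion}
Let $(M,g)$ be a complete oriented three-manifold. Suppose that
\begin{align}
\|f\|&\le C\|df\|,\label{eq:P0}\\
\Bigl|\int_M\alpha\wedge\omega'\Bigr|&\le C\|d\alpha\|\,\|\omega'\|\label{eq:P1}
\end{align}
for all $f\in C_c^\infty(M)$, all $\alpha\in\Omega^1_c(M)$ and all smooth closed square-integrable two-forms $\omega'$. Then $0\notin\spec(M,g)$.
\end{lemma}

\begin{proof}
By \eqref{eq:P0} and the Hodge star, it remains to treat one-forms. Let $\alpha\in\Omega_c^1(M)$. Its projection onto the closure of $dC_c^\infty(M)$ is $df$, where $\|f\|\le C\|df\|$ by \eqref{eq:P0}. Since $\Delta f=d^*\alpha$, the function $f$ is smooth. We have $\|df\|^2=\langle f,d^*\alpha\rangle$, so $\|df\|\le C\|d^*\alpha\|$. The form $\omega'=*(\alpha-df)$ is smooth, closed and square-integrable, and $\int\alpha\wedge\omega'=\|\omega'\|^2$. So \eqref{eq:P1} gives $\|\alpha-df\|\le C\|d\alpha\|$.
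\end{proof}

\subsection{Forms on an end}
Identify $M$ with $\Mb\cup([0,\infty)\times\partial\Mb)$, and let $\Sigma$ be a component of $\partial\Mb$. We use metrics $dt^2+g_t$ on $[0,\infty)\times\Sigma$. Let $\mu_t$ be the area form of $g_t$, and denote $t$-derivatives by a dot. For a one-form $a$ and a two-form $b$ on $\Sigma$, let $\|a\|_t$ and $\|b\|_t$ be the $L^2$ norms for $g_t$. The first depends only on the conformal class of $g_t$, and $\|b\|_t^2=\int_\Sigma(b/\mu_t)^2\mu_t$. For a one-form $\alpha$ on the end we always write
\[
\alpha=a+u\,dt,\qquad d\alpha=b+dt\wedge\beta,\qquad b=\partial a,\qquad \beta=\dot a-\partial u.
\]
Thus $\dot b=\partial\beta$ and $\|d\alpha\|^2=\int(\|b\|_t^2+\|\beta\|_t^2)\,dt$. Let $J$ be an interval, and suppose that $\alpha$ vanishes near $\partial J\times\Sigma$. Since $\int_\Sigma u\,b'=-\int_\Sigma(\dot a-\beta)\wedge a'$, every one-form $\alpha'$ on $J\times\Sigma$ satisfies
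\begin{equation}\label{eq:helicity}
\int_{J\times\Sigma}\alpha\wedge d\alpha'=\int_Jdt\int_\Sigma\bigl(\beta\wedge a'-a\wedge\beta'-\dot a\wedge a'\bigr),
\end{equation}
where $J\times\Sigma$ has the product orientation.

\subsection{The Gauss--Manin connection}\label{ssec:GM}
From now until \S\ref{ssec:conclusion} we assume that $H^1(\Mb)\to H^1(\partial\Mb)$ is injective.

\begin{lemma}\label{lem:Phi}
There is an orientation-preserving diffeomorphism $\Phi$ of $\partial\Mb$, equal to the identity near a closed disc in each component, with the following properties. The space $H^1(\partial\Mb)$ is the sum of the subspaces $H^s$ and $H^u$ on which the eigenvalues of $\Phi^*$ have modulus greater than one and less than one, respectively. The image of $H^1(\Mb)$ meets $H^s$ only in zero.
\end{lemma}

\begin{proof}
By Poincar\'e duality the image $L$ of $H^1(\Mb)$ is Lagrangian. Choose disjoint one-holed tori in $\partial\Mb$ that split $H^1(\partial\Mb)$ into symplectic planes. A Lagrangian subspace is transverse to at least one coordinate Lagrangian subspace \cite[\S41]{Ar}. So there is a line in each plane such that the sum of these lines is transverse to $L$. This is an open condition, and the expanding lines of hyperbolic elements of $\mathrm{SL}_2(\ZZ)$ are dense in the projective line. Each element of $\mathrm{SL}_2(\ZZ)$ is induced by a compactly supported diffeomorphism of the one-holed torus, and we take $\Phi$ to be a product of these.
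\end{proof}

On a component $\Sigma$, identify the disc of Lemma~\ref{lem:Phi} with $D=\{z\in\CC:|z|\le5\}$. Choose a smooth family of metrics $h_t$ on $\Sigma$, Euclidean on $D$, with $h_{t+1}=\Phi^*h_t$. Let $dA_t$ be its area form. Choose also a smooth family of linear maps $Z_t$ that send a class $x\in H^1(\Sigma)$ to a closed representative vanishing on $D$, with $Z_{t+1}\Phi^*=\Phi^*Z_t$. Both families exist by convex interpolation on $[0,1]$. Let $|x|_t$ be the $L^2$ norm of $Z_tx$ for $h_t$. Since $|\Phi^*x|_{t+1}=|x|_t$, this norm decays exponentially on $H^s$ and grows exponentially on $H^u$.

All our metrics will satisfy
\begin{equation}\label{eq:offD}
g_t=\xi(t)^2h_t\quad\text{on }\Sigma\setminus D,\qquad 0<\xi\le1.
\end{equation}
The \emph{harmonic part} of a one-form $\alpha$ is the path $\gamma(t)\in H^1(\Sigma)$ defined by
\[
\int_\Sigma Z_t\gamma(t)\wedge Z_tx=\int_\Sigma a(t)\wedge Z_tx\qquad\text{for all }x\in H^1(\Sigma).
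\]
It is unchanged when $\alpha$ is replaced by $\alpha+df$. We put $\|\gamma\|^2=\int|\gamma(t)|_t^2\,dt$, and let $\gamma=\gamma^s+\gamma^u$ be the decomposition given by Lemma~\ref{lem:Phi}.

\begin{lemma}\label{lem:GM}
With a constant independent of $t$ and $\xi$, we have $|\dot\gamma|_t\le C(\|b\|_t+\|\beta\|_t)$. If $\alpha$ has compact support, then on $[0,\infty)$
\[
\|\gamma^u\|\le C\|d\alpha\|,\qquad \|\gamma^s\|\le C\bigl(\|d\alpha\|+|\gamma(0)|_0\bigr).
\]
\end{lemma}

\begin{proof}
The form $\dot Z_tx$ is exact and vanishes on $D$, so it equals $\partial v$ with $v=0$ on $D$. By periodicity, the norm of $v$ in $L^2(dA_t)$ is at most $C|x|_t$. The cup product of $\dot\gamma$ with $x$ is
\[
\int_\Sigma\dot a\wedge Z_tx+\int_\Sigma a\wedge\partial v=\int_\Sigma\beta\wedge Z_tx+\int_\Sigma v\,b.
\]
By \eqref{eq:offD} this is at most $C(\|\beta\|_t+\|b\|_t)|x|_t$. The cup product is non-degenerate, uniformly in $t$ by periodicity, and the first claim follows. For the second, write $\gamma^u(t)=-\int_t^\infty\dot\gamma^u$ and $\gamma^s(t)=\gamma^s(0)+\int_0^t\dot\gamma^s$. In the norms $|\cdot|_t$ both integral operators have exponentially decaying kernels, so Young's inequality applies.
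\end{proof}

\section{Braided strands}\label{sec:strands}

Fix one component $\Sigma_0$ of $\partial\Mb$. The constructions of this section take place in the disc $D\subset\Sigma_0$. Here and in \S\ref{sec:split}, $C$ denotes a constant independent of the index $k$ and the function $\xi$. A constant $C_k$ may depend on $k$ and on the motion defined below, but not on $\xi$.

\subsection{The motion}
For $k\ge1$ put
\[
N_k=4^k,\qquad \sigma_k=2^{-k},\qquad R_k=\tfrac1{10}N_k^{-2},\qquad r_k=\tfrac12R_k\exp(-1/\sigma_k).
\]
The \emph{$k$-th generation} $\cG_k$ is a set of $N_k$ labels $e$, placed at the real points $z_e^0=(-1)^k(1+j/N_k)$ with $1\le j\le N_k$. Put $\cG_0=\emptyset$ and $\cP_k=\cG_{k-1}\cup\cG_k$. For $e\in\cG_k$ we write $\sigma_e,R_e,r_e$ for $\sigma_k,R_k,r_k$, and put
\[
B_e=\{|z-z_e^0|\le r_e\},\qquad D_e=\{|z-z_e^0|\le R_e\}.
\]
Let $b_e\ge0$ be a smooth radial two-form supported in $B_e$ with integral one, obtained by rescaling a fixed form.

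During $[k,k+1]$ we move the points of $\cP_k$ along paths $z_e(t)$. Let $\pi$ be a permutation of their positions, and let $\epsilon$ assign a sign $\epsilon_{ee'}$ to each unordered pair of labels. Write $\pi$ as a shortest product of transpositions of neighbours on the real line, so that each pair is exchanged at most once. Perform each exchange by rotating the two points through a half-turn about their midpoint, in the direction $\epsilon_{ee'}$. Hold the resulting configuration for some time, and then retrace the path. We call this an \emph{excursion}.

A \emph{cycle} consists of one excursion for each pair $(\pi,\epsilon)$, all with the same holding time. It is parametrized smoothly and is stationary near its ends. The motion on $[k,k+1]$ consists of $\nu_k$ identical cycles, where $\nu_k$ is a multiple of four. At all times $|z_e|\le2$ and $|z_e-z_{e'}|\ge1/N_k$.

The discs of radius $2R_e$ about the moving points are disjoint. By isotopy extension there is a smooth family of diffeomorphisms $\varphi_t$, supported in $\{|z|<3\}$, with
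\begin{equation}\label{eq:translate}
\varphi_t(z_e^0+w)=z_e(t)+w\qquad(|w|\le R_e,\ e\in\cP_k,\ k\le t\le k+1).
\end{equation}
We retrace the isotopy on the way back, so that $\varphi_t$ is the identity between excursions. For $t\le1$ we let $\varphi_t$ be the identity.

For $e\ne e'$ let $2\pi\theta_{ee'}(t)$ be the change in the argument of $z_e-z_{e'}$ since time $k$, and put $\theta_{ee}=0$. The matrix $\theta$ is symmetric and vanishes between excursions. While the configuration $(\pi,\epsilon)$ is held, $\theta_{ee'}=\epsilon_{ee'}/2$ if $\pi$ reverses the order of the pair, and $\theta_{ee'}=0$ otherwise.

Let $U_e$ be the convolution of $(2\pi)^{-1}\log|z|$ with the translate of $b_e$ centred at $z_e(t)$, and let $V_e=*\,\partial U_e$. Then $\partial V_e$ is that translate, and $V_e=(2\pi)^{-1}\partial\arg(z-z_e)$ for $|z-z_e|\ge r_e$. For a finite set $\cP$ let $\RR^{\cP}_0$ be the space of vectors $y=(y_e)_{e\in\cP}$ with $\sum y_e=0$, with its Euclidean norm. For $y\in\RR^{\cP_k}_0$ the function $\sum y_eU_e$ is smooth on the Riemann sphere. We put
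\[
V_ty=\sum_ey_eV_e,\qquad Q_t(y)=\int_\CC|V_ty|^2+\sigma_k|\theta(t)y|^2.
\]

\begin{lemma}\label{lem:average}
The timing of the cycle and the number $\nu_k$ can be chosen so that
\[
\int_IQ_t(y(t))\,dt\le C\sigma_k^{-1}\int_I\bigl(|y|^2+|\dot y|^2\bigr)\,dt
\]
for each quarter $I$ of $[k,k+1]$ and every smooth $y\colon I\to\RR^{\cP_k}_0$.
\end{lemma}

\begin{proof}
First let $y$ be constant. Integration by parts and the mean value property give
\[
\int_\CC|V_ty|^2=\sum_ey_e^2\Bigl(\frac1{2\pi}\log\frac1{r_e}+c_0\Bigr)-\frac1{2\pi}\sum_{e\ne e'}y_ey_{e'}\log|z_e-z_{e'}|,
\]
where $c_0$ is a fixed constant. The first sum is at most $C\sigma_k^{-1}|y|^2$. The average of $\log|z_e-z_{e'}|$ over all permutations is a number $\ell\le\log4$ that does not depend on the pair. Since $\sum_{e\ne e'}y_ey_{e'}=-|y|^2$, the second term has average $\ell|y|^2/2\pi$. For a fixed permutation, the mixed terms in $|\theta y|^2$ cancel when we average over $\epsilon$. So the average of $\sigma_k|\theta y|^2$ is at most $\sigma_kN_k|y|^2=\sigma_k^{-1}|y|^2$.

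The supremum $\Lambda_k$ of $Q_t(y)$ over all $t$ and all unit vectors $y$ does not depend on the timing. Let the points move only during a fraction less than $1/\Lambda_k$ of the cycle. Then the mean of $Q_t(y)$ over a cycle is at most $C\sigma_k^{-1}|y|^2$.

Now let $y$ vary, and let $\bar y$ be its mean over one cycle $I'$, which has length $1/\nu_k$. From $Q_t(y)\le2Q_t(\bar y)+2\Lambda_k|y-\bar y|^2$ and the Poincar\'e inequality we get
\[
\int_{I'}Q_t(y(t))\,dt\le C\sigma_k^{-1}\int_{I'}|y|^2\,dt+2\Lambda_k\nu_k^{-2}\int_{I'}|\dot y|^2\,dt.
\]
Take $\nu_k^2\ge\Lambda_k$ and sum over the cycles in $I$.
\end{proof}

\subsection{The metric}
Fix a smooth function $\zeta\colon\RR\to[0,1]$ that is supported in $[\frac14,\frac74]$, equals one on $[\frac13,\frac53]$, and is monotone on each side of $1$. Put $\zeta_k(t)=\zeta(t-k)$. On $\Sigma_0$ let $g_t$ be the metric conformal to $\varphi_t^*h_t$ with area form
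\begin{equation}\label{eq:area}
\mu_t=\xi(t)^2dA_t+\sum_{k\ge1}\zeta_k(t)\,\sigma_k\sum_{e\in\cG_k}b_e.
\end{equation}
Thus the $k$-th generation has total area $\sigma_kN_k=2^k$. On the other components of $\partial\Mb$ put $g_t=\xi(t)^2h_t$. Extend $dt^2+g_t$ to a smooth metric $g$ on $M$. It is complete because $|dt|=1$ on the ends, and it satisfies \eqref{eq:offD}.

The \emph{slabs} of index $k\ge0$ are the intervals $[k,k+1]$ and $[k+\frac34,k+\frac54]$. Their \emph{pools} are $\cP_k$ and $\cG_k$, respectively, with $\cP_0=\emptyset$. On the components other than $\Sigma_0$ all pools are empty. The interiors of the slabs cover $(0,\infty)$. Over a slab, only the labels in its pool contribute to \eqref{eq:area}. For these labels the discs $D_e$ are disjoint, and $g_t$ is conformal to the Euclidean metric on $D_e$ by \eqref{eq:translate}.

The smooth function $\xi$ is chosen last. We require that
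\begin{equation}\label{eq:cusp}
\partial_t\bigl(\xi^2dA_t\bigr)\le-\xi^2dA_t,
\end{equation}
and that $\xi$ satisfy finitely many inequalities of the form $C_k\xi\le1$ on each slab, which appear below. These requirements are compatible, since $\partial_t\log dA_t$ is bounded and $\xi$ may decrease as fast as we please.

\subsection{Primitives for the strands}
For each label $e$ choose a radial cutoff $\psi_e$, supported in the interior of $D_e$ and equal to one for $|z-z_e^0|\le2r_e$, such that
\begin{equation}\label{eq:sheath}
\int|\partial\psi_e|^2\le C\sigma_e.
\end{equation}
A fixed function of $\sigma_e\log(R_e/|z-z_e^0|)$ will do, by the choice of $r_e$.

\begin{proposition}\label{prop:vortex}
Let $J$ be a slab of index $k$ with non-empty pool $\cP$. There is a smooth family $A_t$, $t\in J$, of linear maps from $\RR^\cP_0$ to one-forms supported in $D$, with the following properties.
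\begin{enumerate}
\item $\partial A_ty=\sum_ey_eb_e$.
\item $\int_\Sigma A_ty\wedge A_ty'=0$ and $\int_\Sigma\dot A_ty\wedge A_ty'=0$ for all $y,y'\in\RR_0^\cP$.
\item For every smooth $y\colon J\to\RR^\cP_0$,
\[
\int_J\|A_ty(t)\|_t^2\,dt\le C\sigma_k^{-1}\int_J\bigl(|y|^2+|\dot y|^2\bigr)\,dt.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We work on the Riemann sphere. For $e'\ne e$, a primitive of $\varphi_t^*V_{e'}$ on $D_e$ is the harmonic function
\[
\Theta_{ee'}(z_e^0+w)=\theta_{ee'}(t)+\frac1{2\pi}\arg\Bigl(1+\frac{w}{z_e-z_{e'}}\Bigr).
\]
On $|z|\ge3$ a primitive of $V_ty$ is $F_\infty=(2\pi)^{-1}\sum y_e\arg(1-z_e/z)$. Let $\psi_\infty$ be a fixed cutoff that vanishes for $|z|\le3$ and equals one for $|z|\ge4$. Put
\[
F_ty=\psi_\infty F_\infty+\sum_{e\in\cP}\psi_e\sum_{e'\ne e}y_{e'}\Theta_{ee'},\qquad A_ty=\varphi_t^*V_ty-\partial F_ty.
\]
This form vanishes for $|z|\ge4$, so we may regard it as a form on $\Sigma_0$. Property (1) follows from \eqref{eq:translate}.

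(2) The forms $V_ty$ and $V_ty'$ are coexact on the sphere, so $\int V_ty\wedge V_ty'=0$. By the mean value property, $\int(F_ty)\,b_e=(\theta y)_e$. Stokes' theorem now gives
\[
\int A_ty\wedge A_ty'=y'\cdot\theta y-y\cdot\theta y'=0.
\]
Next put $v_e=(2\pi)^{-1}\partial_t\arg(\varphi_t-z_e(t))$. This function vanishes on $D_e$ and is smooth on the sphere. We have $\partial_t(\varphi_t^*V_e)=\partial v_e$, and $\dot\Theta_{ee'}=v_{e'}$ on $D_e$. So $\dot A_ty=\partial v$, where $v=\sum y_ev_e-\dot F_ty$ vanishes on every $B_e$ with $e\in\cP$. Hence $\int\dot A_ty\wedge A_ty'=-\sum y'_e\int v\,b_e=0$.

(3) By conformal invariance, $\|\varphi_t^*V_ty\|_t^2=\int_\CC|V_ty|^2$. The function $F_\infty$ has mean zero on circles about the origin. By the Poincar\'e inequality on the annulus $3\le|z|\le4$, the energy of $\psi_\infty F_\infty$ is at most $C\int_\CC|V_ty|^2$. By \eqref{eq:sheath}, the energy of $\sum_e\psi_e(\theta y)_e$ is at most $C\sigma_k|\theta y|^2$. On $D_e$ we have $|\Theta_{ee'}-\theta_{ee'}|\le CR_kN_k$ and $|\partial\Theta_{ee'}|\le CN_k$, so
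\[
\bigl\|\partial\bigl(\psi_e(\Theta_{ee'}-\theta_{ee'})\bigr)\bigr\|_t\le CR_kN_k\le C/N_k.
\]
Since $|\cP|\le2N_k$ and the $D_e$ are disjoint, these remaining terms of $F_ty$ have total energy at most $C|y|^2$. Therefore $\|A_ty\|_t^2\le C(Q_t(y)+|y|^2)$. The slab $J$ is a union of quarters of unit intervals, on each of which the labels in $\cP$ are among those being moved. Lemma~\ref{lem:average} gives (3).
\end{proof}

\section{The Hodge splitting}\label{sec:split}

Let $J$ be a slab of index $k$, let $\Sigma$ be any component of $\partial\Mb$, and let $\cP$ be the pool. For a family $a(t)$ of one-forms on $\Sigma$ put $\|a\|^2=\int_J\|a(t)\|_t^2\,dt$. For a one-form $\alpha$ on $J\times\Sigma$ with harmonic part $\gamma$ put
\[
[\alpha]_J^2=\|d\alpha\|^2+\|\gamma\|^2,
\]
where both norms are taken over $J$. Let $\xi_J=\sup_J\xi$.

We split $a(t)$, modulo exact forms, into a form $\Gamma$ that represents the harmonic part and a primitive $A+q+s$ of $b$. The term $A$ carries the fluxes through the strands, $q$ redistributes flux within each strand, and $s$ accounts for the rest of $\Sigma$.

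\begin{proposition}\label{prop:split}
There are smooth families $\Gamma,A,q,s$ of one-forms on $\Sigma$, whose values at time $t$ depend linearly on $a(t)$, with the following properties. For each $t$ the difference between $a$ and $a^\sharp=\Gamma+A+q+s$ is exact. We have $A=A_ty(t)$ for a smooth path $y$ in $\RR_0^\cP$, and $A=0$ if $\cP=\emptyset$. Moreover
\begin{gather}
\|\Gamma\|+\|\dot\Gamma\|+\|q\|+\|\dot q\|+\|A\|\le C[\alpha]_J,\label{eq:uniform}\\
\|\dot A\|+\|\dot s\|\le C_k[\alpha]_J,\qquad \|s\|\le C_k\xi_J[\alpha]_J.\label{eq:small}
\end{gather}
\end{proposition}

\begin{proof}
Put $\Gamma=Z_t\gamma(t)$. Its bounds follow from Lemma~\ref{lem:GM} and periodicity. Below, a set written as a subscript on a norm is the domain of integration.

\emph{The fluxes.} For $e\in\cP$ put $y^0_e=\int_\Sigma\psi_eb$, and let $y$ be the orthogonal projection of $y^0$ onto $\RR^\cP_0$. The $\mu_t$-area of $D_e$ is at most $C\sigma_k$, so $|y_e^0|^2\le C\sigma_k\|b\|^2_{t,D_e}$. From $\dot b=\partial\beta$ we get $\dot y^0_e=-\int\partial\psi_e\wedge\beta$, so $|\dot y^0_e|^2\le C\sigma_k\|\beta\|^2_{t,D_e}$ by \eqref{eq:sheath}. Hence
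\[
\int_J\bigl(|y|^2+|\dot y|^2\bigr)\,dt\le C\sigma_k\|d\alpha\|^2.
\]
Proposition~\ref{prop:vortex}(3) shows that $A=A_ty(t)$ satisfies $\|A\|\le C\|d\alpha\|$. Clearly $\|\dot A\|\le C_k\|d\alpha\|$.

\emph{The local primitives.} On the disc of radius two there is a linear operator $T$ that sends a smooth compactly supported two-form $\eta$ with integral zero to a smooth compactly supported one-form with $\partial T\eta=\eta$. It is a pseudodifferential operator of order $-1$ \cite{CM}. In particular, on forms supported in a fixed compact set it is bounded from $L^2$ to $L^2$ and from $W^{-1,2}$ to $L^2$.

Rescale $T$ to an operator $T_e$ on the disc $\{|z-z_e^0|<2r_e\}$. Let $\chi_e$ be a rescaled fixed cutoff that is supported in this disc and equals one on $B_e$. Put
\[
q_e=T_e\Bigl(\chi_eb-\Bigl(\int\chi_eb\Bigr)b_e\Bigr),\qquad q=\sum_{e\in\cP}q_e.
\]
On this disc $\mu_t$ is at most $C\sigma_kr_e^{-2}$ times the Euclidean area form. Scaling therefore gives $\|q_e\|_t^2\le C\sigma_k\|b\|^2_{t,D_e}$. The form $\dot q_e$ is given by the same formula with $\partial\beta$ in place of $b$. The $W^{-1,2}$ bound and conformal invariance give $\|\dot q_e\|_t\le C\|\beta\|_{t,D_e}$. The $q_e$ have disjoint supports, so \eqref{eq:uniform} follows.

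\emph{The remainder.} Put
\[
\rho=b-\partial A-\partial q=\Bigl(1-\sum_e\chi_e\Bigr)b+\sum_e\Bigl(\int\chi_eb-y_e\Bigr)b_e.
\]
The number $\int\chi_eb-y_e$ is the sum of $\int(\chi_e-\psi_e)b$ and the mean of $y^0$. Since $\int b=0$, that mean is $-|\cP|^{-1}\int(1-\sum\psi_e)b$. So $\rho$ is obtained from $b$ by a linear operator that is independent of $t$ and involves only the values of $b$ outside the discs $B_e$. There $\mu_t=\xi^2dA_t$. In terms of a fixed metric on $\Sigma$ we conclude that
\[
\|\rho\|_{L^2}\le C_k\,\xi(t)\|b\|_t,\qquad \|\dot\rho\|_{W^{-1,2}}\le C_k\|\beta\|_t.
\]
Let $s^0$ be the coexact primitive of the exact form $\rho$ for this fixed metric. Subtract from $s^0$ a form in the image of $Z_t$, so that the result $s$ satisfies $\int s\wedge Z_tx=0$ for all $x$. Elliptic estimates give the bounds on $s$ and $\dot s$ in \eqref{eq:small}.

By construction $\partial a^\sharp=b$. The forms $A$ and $q$ are supported in $D$, where $Z_tx$ vanishes. Hence the closed form $a-a^\sharp$ has zero cup product with every class, and it is exact.
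\end{proof}

We take $\xi_J$ so small that $C_k\xi_J\le1$ and $C_k^2\xi_J\le1$ for the constant in \eqref{eq:small}. Then
\begin{equation}\label{eq:sharp}
\|a^\sharp\|\le C[\alpha]_J.
\end{equation}

\begin{proposition}\label{prop:slab}
Let $\alpha$ be a smooth one-form on $J\times\Sigma$ that vanishes near $\partial J\times\Sigma$. Let $\omega'$ be a smooth closed two-form on $J\times\Sigma$ with $\int_\Sigma\omega'=0$. Then
\[
\Bigl|\int_{J\times\Sigma}\alpha\wedge\omega'\Bigr|\le C[\alpha]_J\,\|\omega'\|.
\]
\end{proposition}

\begin{proof}
Write $\omega'=d\alpha'$. After adding a closed form to $\alpha'$, its harmonic part vanishes at one end of $J$. Then $[\alpha']_J\le C\|\omega'\|$ by Lemma~\ref{lem:GM}.

We have $a-a^\sharp=\partial f$ for a smooth function $f$ on $J\times\Sigma$, normalized to have mean zero on each cross-section. It vanishes near $\partial J\times\Sigma$. Replacing $\alpha$ by $\alpha-df$ changes neither side of the inequality, so we may assume that $a=a^\sharp$. In the same way we may assume that $a'=a'^\sharp$. By \eqref{eq:sharp}, the first two terms on the right of \eqref{eq:helicity} are at most $C[\alpha]_J[\alpha']_J$.

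In the last term of \eqref{eq:helicity}, expand $a$ and $a'$ into their four summands. The summands of $a$ vanish near $\partial J$, so in each product we may move the $t$-derivative to either factor. There are three cases.

If one factor is $s$ or $s'$, put the derivative on the other factor. By \eqref{eq:uniform} and \eqref{eq:small} the integral is at most $(C+C_k)C_k\xi_J[\alpha]_J[\alpha']_J$, and this coefficient is bounded by the choice of $\xi_J$.

If neither factor is $s$ or $s'$, and one is among $\Gamma,q,\Gamma',q'$, put the derivative on that factor and use \eqref{eq:uniform}.

The only remaining product is
\[
\int_\Sigma\dot A\wedge A'=\int_\Sigma\dot A_ty\wedge A_ty'+\int_\Sigma A_t\dot y\wedge A_ty',
\]
and it vanishes by Proposition~\ref{prop:vortex}(2).
\end{proof}

\section{Proof of Theorem~B}\label{sec:proofB}

Let $K=\Mb\cup([0,2]\times\partial\Mb)$. Estimates on $K$ may depend on the final metric $g$. They impose no condition on $\xi$.

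\subsection{Functions}

\begin{proposition}\label{prop:functions}
The metric $g$ satisfies \eqref{eq:P0}.
\end{proposition}

\begin{proof}
Let $f\in C_c^\infty(M)$, and consider first the end over $\Sigma_0$. Let $E_k$ be the integral of $|df|^2$ over $[k,k+2]\times\Sigma_0$, and put $f_e(t)=\int_{\Sigma_0}f\,b_e$. Let $m_k(t)$ be the mean of the $f_e$ with $e\in\cG_k$, and let $f_k^\perp=(f_e-m_k)_{e\in\cG_k}$. By \eqref{eq:area} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:along}
\sigma_k\int\zeta_k|\dot f_k^\perp|^2\,dt+2^k\int\zeta_k\dot m_k^2\,dt\le E_k.
\end{equation}
For $J=[k,k+1]$ and $y\colon J\to\RR_0^{\cP_k}$ we have $\sum y_ef_e=-\int_{\Sigma_0}\partial f\wedge A_ty$. Proposition~\ref{prop:vortex}(3) therefore gives
\begin{equation}\label{eq:across}
\Bigl|\int_J\sum_ey_ef_e\,dt\Bigr|^2\le C\sigma_k^{-1}\int_{J\times\Sigma_0}|df|^2\cdot\int_J\bigl(|y|^2+|\dot y|^2\bigr)\,dt.
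\end{equation}

Put $X_k=\sigma_k\int\zeta_k|f_k^\perp|^2\,dt$. Apply \eqref{eq:across} to $y=\zeta_kf_k^\perp$ on $[k,k+1]$ and on $[k+1,k+2]$. Using $\zeta^2\le\zeta$, $\dot\zeta^2\le C\zeta$ and \eqref{eq:along}, we obtain $X_k^2\le CE_k(X_k+E_k)$. Hence $X_k\le CE_k$.

Put $\bar m_k=m_k(k+1)$. By \eqref{eq:along} and the monotonicity of $\zeta$ on each side of $1$,
\begin{equation}\label{eq:osc}
\zeta_k(t)\,|m_k(t)-\bar m_k|^2\le2^{-k}E_k\qquad\text{for all }t.
\end{equation}
Let $\eta\ge0$ be a fixed bump function with integral one, supported in $[\frac13,\frac23]$. On $[k+1,k+2]$ apply \eqref{eq:across} to $\eta(t-k-1)$ times the vector that equals $1/N_k$ on $\cG_k$ and $-1/N_{k+1}$ on $\cG_{k+1}$. This gives
\[
\Bigl|\int\eta(t-k-1)(m_k-m_{k+1})\,dt\Bigr|^2\le\frac{CE_k}{\sigma_kN_k}=C2^{-k}E_k.
\]
With \eqref{eq:osc} it follows that $|\bar m_k-\bar m_{k+1}|^2\le C2^{-k}(E_k+E_{k+1})$. Since $\bar m_k=0$ for large $k$,
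\[
2^{k/2}|\bar m_k|\le C\sum_{j\ge k}2^{-(j-k)/2}(E_j+E_{j+1})^{1/2}.
\]
Young's inequality and \eqref{eq:osc} now give
\begin{equation}\label{eq:means}
\sum_k2^k\int\zeta_km_k^2\,dt\le C\|df\|^2.
\end{equation}

We estimate $\int f^2\mu_t$ by treating the two terms of \eqref{eq:area} separately. The scale-invariant Poincar\'e inequality on $B_e$ gives $\int f^2b_e\le2f_e^2+C\|\partial f\|^2_{t,B_e}$. Also $\sum_{e\in\cG_k}f_e^2=|f_k^\perp|^2+N_km_k^2$. So the $k$-th generation contributes at most $C(E_k+X_k+2^k\int\zeta_km_k^2\,dt)$. For $t\in[k+\frac13,k+\frac43]$ we have $\zeta_k=1$, and the Poincar\'e inequality on $\Sigma_0$ gives
\[
\xi^2\int_{\Sigma_0}f^2\,dA_t\le C_k\xi^2\bigl(\|\partial f\|_t^2+m_k^2\bigr).
\]
We take $\xi$ so small that $C_k\xi^2\le1$ on this interval. By \eqref{eq:means}, the $L^2$ norm of $f$ on $[\frac43,\infty)\times\Sigma_0$ is then at most $C\|df\|$.

This set meets the interior of the compact connected manifold $K$. The Poincar\'e inequality on $K$ therefore gives $\|f\|_K\le C\|df\|$. On each of the other ends $\dot\mu_t\le-\mu_t$ by \eqref{eq:cusp}. If $f$ vanishes at $t=0$, this implies
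\[
\iint f^2\mu_t\,dt\le-\iint f^2\dot\mu_t\,dt=2\iint f\dot f\,\mu_t\,dt,
\]
so $\|f\|\le2\|df\|$ on that end. The general case follows by cutting off $f$ in $0\le t\le1$ and using the bound on $K$.
\end{proof}

\subsection{One-forms}

\begin{proposition}\label{prop:oneforms}
The metric $g$ satisfies \eqref{eq:P1}.
\end{proposition}

\begin{proof}
The flux of $\omega'$ through a cross-section of an end does not depend on $t$. On the ends other than that over $\Sigma_0$, the cross-sections have bounded area and $\omega'$ is square-integrable, so the flux is zero. By Stokes' theorem the flux through $\Sigma_0$ is zero as well. Hence Proposition~\ref{prop:slab} applies to $\omega'$ on every slab. Both sides of \eqref{eq:P1} are unchanged if we add to $\alpha$ the differential of a compactly supported function.

\emph{The harmonic part.} Hodge theory on $K$ with absolute boundary conditions \cite{Sc} gives
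\[
\alpha|_K=\alpha_0+\kappa+df,\qquad \|\alpha_0\|_K\le C\|d\alpha\|,
\]
where $\kappa$ lies in a finite-dimensional space of closed forms isomorphic to $H^1(\Mb)$. Extending $f$ with compact support, we may assume that $f=0$.

On $[0,2]$ the harmonic part $\gamma$ of $\alpha$ differs from the constant class $[\kappa|_{\partial\Mb}]$ by a path of norm at most $C\|\alpha_0\|_K$. By Lemma~\ref{lem:GM}, the $H^u$-component of this class is thus bounded by $C\|d\alpha\|$. The map from $\kappa$ to this component is injective, by the hypothesis on $\Mb$ and Lemma~\ref{lem:Phi}. So $\|\kappa\|_K\le C\|d\alpha\|$. It follows that $\alpha$ on $K$ and $\gamma$ on $[0,2]$ have norms at most $C\|d\alpha\|$. The estimate for $\dot\gamma$ in Lemma~\ref{lem:GM} then bounds $\gamma(0)$, and the last estimate of that lemma bounds $\gamma^s$. We have shown that
\begin{equation}\label{eq:core}
\|\alpha\|_K+\|\gamma\|\le C\|d\alpha\|,
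\end{equation}
where $\|\gamma\|$ is taken over all the ends.

\emph{Localization.} Let $p$ be a cutoff that equals one on $\Mb$ and for $t\le1$, is supported in the interior of $K$, and depends only on $t$ on the ends. By \eqref{eq:core}, $|\int p\alpha\wedge\omega'|\le C\|d\alpha\|\|\omega'\|$. The form $\alpha_1=(1-p)\alpha$ is supported in $t\ge1$, and $\sum_J[\alpha_1]_J^2\le C\|d\alpha\|^2$. Here and below the sum is over the slabs of all the ends.

Choose functions $p_J(t)$ with values in $[0,1]$ and uniformly bounded derivatives, supported in the interiors of the slabs $J$, whose sum is one on $[1,\infty)$. On $J$ write $a_1-a_{1,J}^\sharp=\partial f_J$ by Proposition~\ref{prop:split}, with $f_J$ of mean zero on each cross-section. The function $\sum p_Jf_J$ has compact support in $t\ge1$. Put
\[
\alpha_2=\alpha_1-d\Bigl(\sum_Jp_Jf_J\Bigr).
\]
Its component along $\Sigma$ is $a_2=\sum p_Ja_{1,J}^\sharp$, so $\|a_2\|\le C\|d\alpha\|$ by \eqref{eq:sharp}. We have
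\[
d(p_J\alpha_2)=p_J\,d\alpha_1+\dot p_J\,dt\wedge a_2,
\]
and the harmonic part of $p_J\alpha_2$ is $p_J$ times that of $\alpha_1$. Therefore $\sum_J[p_J\alpha_2]_J^2\le C\|d\alpha\|^2$. The slabs have bounded overlap, so Proposition~\ref{prop:slab} and the Cauchy--Schwarz inequality give
\[
\Bigl|\int_M\alpha_1\wedge\omega'\Bigr|=\Bigl|\sum_J\int p_J\alpha_2\wedge\omega'\Bigr|\le C\|d\alpha\|\,\|\omega'\|.\qedhere
\]
\end{proof}

\subsection{Conclusion}\label{ssec:conclusion}
If $H^1(\Mb)\to H^1(\partial\Mb)$ is injective, then $0\notin\spec(M,g)$ by Lemma~\ref{lem:criterion} and Propositions~\ref{prop:functions} and~\ref{prop:oneforms}.

Conversely, a non-zero class in the kernel is represented by a closed compactly supported one-form $\alpha$ on $M$. By Poincar\'e duality there is a closed compactly supported two-form $\omega'$ with $\int\alpha\wedge\omega'\ne0$. For any complete metric, $\alpha$ therefore lies outside the closure of $dC_c^\infty(M)$. Its component orthogonal to this closure is a non-zero square-integrable harmonic form, so $0\in\spec(M,g)$. \qed

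\section{Euclidean space and further examples}\label{sec:examples}

\begin{proof}[Proof of Theorem~A]
Apply Theorem~B to the three-ball. This gives a complete metric on $\RR^3$ with $\Delta\ge c>0$ in all degrees. For $n>3$ take its product with the flat metric on $\RR^{n-3}$. The Hodge Laplacian of a product is $\Delta\otimes1+1\otimes\Delta$, so it is again bounded below by $c$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Let $n=\dim M$ and $\cD=d+d^*$, so that $\|\cD\alpha\|\ge c\|\alpha\|$ for compactly supported $\alpha$. By completeness there is a smooth proper function $r\ge0$ with $|dr|\le1$. Put $\lambda=1+\varepsilon r$ and $\tilde g=\lambda^{-2}g$. This metric is complete, because $\int_0^\infty(1+\varepsilon r)^{-1}dr=\infty$.

Multiplication by $\lambda^{p-n/2}$ on $p$-forms is a unitary map from $L^2(\tilde g)$ to $L^2(g)$. It carries $d$ to $\lambda d+(n/2-p)\,d\lambda\wedge$. So it carries the operator $d+d^*$ of $\tilde g$ to $\tilde\cD=\cD\lambda+W$, where $W$ is a bundle endomorphism of norm at most $C_n\varepsilon$. If $C_n\varepsilon\le c/2$, then
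\[
\|\tilde\cD\alpha\|\ge c\|\lambda\alpha\|-\tfrac c2\|\alpha\|\ge\tfrac c2\|\lambda\alpha\|.
\]
Hence $\tilde\cD$ is invertible. Since $\lambda$ is proper, this inequality, interior elliptic estimates and Rellich's lemma show that its inverse is compact.
\end{proof}

\begin{corollary}\label{cor:links}
The following manifolds carry complete metrics whose Hodge Laplacian has discrete spectrum contained in $(0,\infty)$:
\begin{enumerate}
\item $\RR^n$, for every $n\ge3$;
\item the interior of any compact connected three-dimensional submanifold $\Mb$, with non-empty boundary, of a rational homology three-sphere.
\end{enumerate}
\end{corollary}

\begin{proof}
In (2), the Mayer--Vietoris sequence shows that $H^1(\Mb)\to H^1(\partial\Mb)$ is injective. Apply Theorems~A, B and~C.
\end{proof}

The second class contains all link complements in $S^3$, all open handlebodies, and $\Sigma\times\RR$ for every closed connected oriented surface $\Sigma$.

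\begin{remark}\label{rem:limits}
We impose no bound on curvature or injectivity radius, and the construction uses the scales $r_k\to0$ in an essential way. We do not know whether Theorem~A holds with bounded geometry. If $\xi$ is small enough, the cross-sections of our metric on $\RR^3$ have bounded diameter, although their area grows like $2^t$. The metric is then quasi-isometric to a half-line in the coarse sense, and it is not uniformly contractible. The zero-in-the-spectrum conjecture for uniformly contractible manifolds, and for universal covers of closed aspherical manifolds, is not affected by our results.
\end{remark}

\end{document}
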